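\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\A{{\mathbb A}}
\def\fa{{\mathfrak a}}\def\fd{{\mathfrak d}}\def\ff{{\mathfrak f}}\def\fn{{\mathfrak n}}
\def\fo{{\mathfrak o}}\def\fp{{\mathfrak p}}\def\fq{{\mathfrak q}}
\def\bK{{\mathbf K}}\def\bT{{\mathbf T}}\def\bj{{\mathbf j}}\def\bm{{\mathbf m}}\def\bt{{\mathbf t}}
\def\cN{{\mathcal N}}\def\cY{{\mathcal Y}}\def\cB{{\mathcal B}}\def\cR{{\mathcal R}}
\def\nr{{\mathrm N}}\def\fin{{\rm fin}}\def\cus{{\rm cus}}\def\cont{{\rm cont}}\def\res{{\rm res}}
\def\bsl{\backslash}\def\e{\varepsilon}\def\ple{\preccurlyeq}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

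\title[Hybrid Weyl bounds for Hilbert modular forms]{Products of Eisenstein series and hybrid Weyl bounds for $L$-functions of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 11F67; Secondary 11F41, 11F72.}

\begin{document}

\begin{abstract}
Let $\pi$ be a holomorphic Hilbert cusp form on ${\rm PGL}(2)$ of weight $(l_v)$ and level $\fn$, and put $L=\prod_v l_v$. We prove the Weyl bound $L_\fin(1/2,\pi)\ll(\nr(\fn)L^2)^{1/6+\e}$ when $\nr(\fn)\le L$ and no prime factor of $\fn$ has norm above $L^{0.915}$. This covers every level with $\nr(\fn)\le L^{0.915}$, prime levels included. For unrestricted $\fn$ we obtain a bound which is subconvex in the level and of Weyl strength in the weight. As an application, we deduce hybrid bounds for quadratic base change $L$-functions.

Keywords: Hilbert modular forms, central $L$-values, Weyl bound.
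\end{abstract}

\maketitle

\section{Introduction}
In this paper we bound central $L$-values of Hilbert cusp forms whose weight and level vary together. We keep the setting of Sugiyama and Tsuzuki \cite{ST}. Thus $F$ is a totally real field of degree $d$, with adele ring $\A$, maximal order $\fo$ and set of real places $\Sigma_\infty$. A weight is a family $l=(l_v)_{v\in\Sigma_\infty}$ of even integers $l_v\ge2$, and we put $L=\prod_v l_v$. By $\Pi_\cus(l,\fn)$ we denote the set of cuspidal representations $\pi$ of ${\rm PGL}(2,\A)$ whose conductor divides $\fn$ and whose component at each $v\in\Sigma_\infty$ is the discrete series of weight $l_v$. For the finite part $L_\fin(1/2,\pi)$ of the central value, the convexity bound is $(\nr(\fn)L^2)^{1/4+\e}$. The {\it Weyl bound} is the same estimate with $1/6$ in place of $1/4$.

Let $\eta$ be a real valued idele class character of conductor $\ff$. The subconvexity theorem of \cite[Theorem 1.3]{ST} states that
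\begin{equation}\label{STbound}
|L_\fin(1/2,\pi)L_\fin(1/2,\pi\otimes\eta)|\ll\nr(\ff)^{3/4+\e}\,\nr(\fn)^{1+\e}\,L^{7/8+\e}
\end{equation}
if all $l_v\ge6$, $\eta$ is odd at every real place, and $\ff$ is prime to $\fn$. Let $\theta\in[0,7/64]$ be an exponent towards the Ramanujan conjecture for ${\rm PGL}(2)$ over $F$ (see \S\ref{spec}); the value $7/64$ is admissible \cite{BB}. The best bound we know of that is uniform in the weight and in an arbitrary level is due to Yang \cite[Theorem B and (1.9)]{Y1}, who extends a result of Blomer and Khan \cite{BK}:
\begin{equation}\label{Yang}
L_\fin(1/2,\pi)\ll(\nr(\fn)L^2)^{(5+2\theta)/24+\e}.
\end{equation}

The Weyl bound is known for levels of special shape. Over $\Q$ it holds at level one \cite{Peng,JM}, for quadratic twists of small level \cite{Young}, and for all odd square levels \cite{HPY}. For square levels over number fields see \cite{Ne,WX}. In the level aspect it also holds for the cube of a prime \cite{Y2}, and over $\Q$ for a form of prime level twisted by a character whose prime conductor has the same size \cite{Khan}. The results for square levels come from the cubic moment. In a square-free level that method gives only the exponent $1/3$ (see \cite{PY}), which is worse than convexity. Our main result allows such levels.

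\begin{thm}\label{T1}
Let $\pi\in\Pi_\cus(l,\fn)$ with $\nr(\fn)\le L$. Put
$$\sigma_0=\frac{1-2\theta}{1-2\theta+6\theta^2},$$
so that $\sigma_0=1600/1747>0.915$ for $\theta=7/64$. If $\nr(\fp)\le L^{\sigma_0}$ for every prime $\fp\mid\fn$, then for any $\e>0$
$$|L_\fin(1/2,\pi)|\ll_{F,\e}(\nr(\fn)L^2)^{1/6+\e}.$$
Without the condition on $\fp$, the same holds with $(1+\theta^2)/6<0.1687$ in place of $1/6$.
\end{thm}

For levels of any size we have the following, which improves \eqref{Yang} in the weight at no cost in the level.

\begin{thm}\label{T2}
For all $l$, $\fn$, $\pi\in\Pi_\cus(l,\fn)$ and $\e>0$,
$$|L_\fin(1/2,\pi)|\ll_{F,\e}(\nr(\fn)L)^\e\bigl\{\nr(\fn)^{(1+\theta)/6}L^{1/3}+\nr(\fn)^{(5+2\theta)/24}L^{7/24}\bigr\}.$$
\end{thm}

As an application, all three exponents in \eqref{STbound} are lowered and its three hypotheses are removed.

\begin{thm}\label{T3}
For all $l$, $\fn$, $\pi\in\Pi_\cus(l,\fn)$, all real valued $\eta$ and $\e>0$,
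$$|L_\fin(1/2,\pi)L_\fin(1/2,\pi\otimes\eta)|\ll_{F,\e}\nr(\fn\ff)^{167/384+\e}L^{2/3+\e}.$$
If $\nr(\fn\ff^2)\le L$ and $\nr(\fp)\le L^{\sigma_0}$ for every prime $\fp\mid\fn$, then $167/384$ may be replaced by $1/3$. This is the Weyl bound in all three aspects.
\end{thm}

The set $\Pi_\cus(l,\fn)$ has about $\nr(\fn)L$ elements, so a fourth moment over it can give the Weyl bound only if $\nr(\fn)\le L$. Theorem~\ref{T1} covers this whole range, except for levels with a prime factor of norm between $L^{\sigma_0}$ and $L$. The exception disappears if $\theta=0$. We do not obtain the Weyl bound for larger levels, nor any exponent below $1/6$. For bounded weight, Theorem~\ref{T2} gives nothing beyond \eqref{Yang}.

Let us explain the method. That a fourth moment over about $l^{1/3}$ consecutive spectral parameters gives the Weyl bound goes back to Jutila \cite{Ju}; see also \cite{BJN,HK}. We use the level to shorten this window to $(L/\nr(\fn))^{1/3}$. The moment is encoded in the $L^2$-norm of a superposition $\Theta$ of about $\nr(\fn)^{1/2}$ products of two Eisenstein series. Following Michel and Venkatesh \cite{MV}, we regroup the four factors in $\|\Theta\|_2^2$, and the cross terms are then damped by the Hecke operator at $\fn$. Their sizes are controlled by averaging an invariant Hermitian form over the group, an idea of Bernstein and Reznikov \cite{BR}, together with H\"ormander's orthogonality argument \cite{Ho}. This gives Theorem~\ref{T2}. For Theorem~\ref{T1} the loss $\nr(\fn)^\theta$ must be removed. To this end we regroup twice more, exchanging the finite and the real places. This step is a soft form of the reciprocity in \cite{BK}, and the treatment of exceptional eigenvalues is in the spirit of \cite{DI}.

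After the preliminaries in \S2, we study products of two incomplete Eisenstein series in \S3. In \S4 we construct $\Theta$ and estimate its norm. In \S5 we relate $\Theta$ to the central value, using the Shintani functions of \cite[\S3]{ST}. The theorems are proved in \S6.

\medskip
\noindent{\bf Basic notation and convention}: We fix a small $\e>0$ and put
$$Q=\nr(\fn),\qquad C=QL^2,\qquad \kappa=C^{-\e}.$$
By the convexity bound we may assume that $C$ is large, so that $\kappa$ is small. Implied constants may depend on $F$ and $\e$. We write $A\ple A'$ for $|A|\ll C^{O(\e)}A'$, where the constant in the exponent depends only on $F$. A smooth function is {\it flat of order $m$} if it is supported in a fixed compact set and its derivatives of order $\le m$ are $O(1)$. We write $\zeta$ for the finite Dedekind zeta function, $D_F$ for the discriminant, and $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$.

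\section{Preliminaries}

\subsection{Groups and Haar measures}
Let $G={\rm PGL}(2)$ and $X=G_F\bsl G_\A$. Let $B=HN$ be the upper triangular subgroup, with $H$ the diagonal torus, and let $\bK=\prod_v\bK_v$ be the standard maximal compact subgroup. The identity components of $G_\infty$ and $\bK_\infty$ are $G^0_\infty$ and $\bK^0_\infty$, and $G^0=G_\infty^0G_\fin$. Right translation is denoted by $R$. Put
$$a(t)=\mat t001,\quad n(x)=\mat1x01,\quad k_\alpha=\mat{\cos\alpha}{-\sin\alpha}{\sin\alpha}{\cos\alpha},\quad a_r=\mat{\cosh r}{\sinh r}{\sinh r}{\cosh r}.$$
Let $w_0=\mat0{-1}10\in G_F$, with archimedean component $w_\infty$. For an integral ideal $\fa$, put $h_\fa=(a(\varpi_v^{-{\rm ord}_v\fa}))_v\in G_\fin$ and $\iota(\fa)=[\bK_\fin:\bK_0(\fa)]$. Here $\varpi_v$ is a prime element at $v$, with residue field of order $q_v$.

We use the measure $dg=d^\times t\,dx\,dk$ for $g=a(t)n(x)k$. The groups $\bK_v$, $\fo_v$, $\fo_v^\times$ have volume one. At real places $dx$ is the Lebesgue measure and $d^\times t=dt/|t|$.

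\subsection{Heights}
Put $y(n(x)a(t)k)=|t|_\A$. For distinct $\gamma,\gamma'\in B_F\bsl G_F$ and for $Z>0$,
\begin{equation}\label{height}
y(\gamma g)\,y(\gamma'g)\le1,\qquad \#\{\gamma\in B_F\bsl G_F\mid y(\gamma g)\ge Z\}\ll1+Z^{-2}.
\end{equation}
The first inequality follows from Hadamard's inequality for the two bottom rows and the product formula. The second holds because $\sum_{\gamma\ne1}y(\gamma g)^2$ is bounded on a Siegel domain.

Put $\|h\|=\sup_g(y(gh)/y(g))^{1/2}$. This function is bi-$\bK$-invariant and is a product of local factors. We have $\|h_\fa\|=\nr(\fa)^{1/2}$, and at a real place $\|h\|$ is the operator norm of a representative of determinant $\pm1$. The Harish-Chandra function $\Xi(h)=\int_\bK y(kh)^{1/2}dk$ satisfies
\begin{equation}\label{Xi}
\|h\|^{-1}\le\Xi(h)\ll\|h\|^{-1+\e},\qquad\int\Xi(hkh')\,dk=\Xi(h)\,\Xi(h').
\end{equation}
The identity holds place by place, and at a real place $k$ may be restricted to rotations.

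Define $\alpha(g)\in(\R/\pi\Z)^d$ by $g_v\in B_vk_{\alpha_v(g)}$ for $v\in\Sigma_\infty$, and put
$$[g]=(y(g),\alpha(g))\in\cY=\R_{>0}\times(\R/\pi\Z)^d.$$
We regard functions on $\cY$ as functions on $G_\A$. The group $G_\infty^0$ acts on $\cY$ by $[g]g'=[gg']$. It acts projectively on the angles, and multiplies $y$ by the Jacobian of that map. A function of one or two variables $y\in\R_{>0}$, and possibly of other variables, is called {\it balanced} if its integral against $y^{-2}dy$ in each $y$-variable vanishes identically. This property is preserved by the action of $G_\infty^0$ and by multiplication by functions of the angles.

\subsection{Spectral decomposition}\label{spec}
We write $U=U^\cus+U^\cont+U^\res$ for the decomposition of $U\in L^2(X)$ into cuspidal, continuous and residual parts. It commutes with $R$ and with complex conjugation. The residual space is spanned by the functions $\chi\circ\det$ with $\chi^2=1$.

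The meaning of $\theta$ is as follows: if a local component of a cuspidal representation of $G_\A$ is a principal series induced from $(\chi_v,\chi_v^{-1})$, then $|\chi_v|=|\cdot|_v^{\sigma}$ with $|\sigma|\le\theta$. Let $h\in G^0$. Suppose that $U,U'\in L^2(X)$ are invariant under $\bK_v$ (under rotations, if $v$ is real) at every place with $h_v\ne1$. The bounds for spherical functions give
\begin{equation}\label{decay}
\begin{aligned}
\langle R(h)U^\cus,U'\rangle&\ll\|h\|^{-1+2\theta+\e}\,\|U^\cus\|_2\|U'^{\cus}\|_2,\\
\langle R(h)U^\cont,U'\rangle&\ll\|h\|^{-1+\e}\,\|U^\cont\|_2\|U'^{\cont}\|_2.
\end{aligned}
\end{equation}
As the continuous spectrum is tempered, the second bound also holds for eigenvectors of the rotations \cite[Theorem 2]{CHH}.

For $f\in C_c^\infty(N_\A H_F\bsl G_\A)$ put $E(f)(g)=\sum_{\gamma\in B_F\bsl G_F}f(\gamma g)$. By the Plancherel formula for these series \cite[\S\S3--4]{GJ}, we have $E(f)^\cus=0$ and
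\begin{equation}\label{planch}
\|E(f)^\cont\|_2^2\ll\|f\|_2^2:=\int_\bK\int_{F^\times\bsl\A^\times}|f(a(t)k)|^2|t|_\A^{-1}d^\times t\,dk.
\end{equation}
If $f\in C_c^\infty(\cY)$ is balanced, then unfolding gives $E(f)^\res=0$, so $E(f)=E(f)^\cont$.

\subsection{Hecke operators}
Put $\bK_\fa=\prod_{v\mid\fa}\bK_v$. On $\bK_\fa$-invariant functions we have the self-adjoint operators
\begin{equation}\label{hecke}
T_\fa=\int_{\bK_\fa}R(kh_\fa)\,dk,\qquad\bT(\fa)=\nr(\fa)^{-1/2}\sum_{\fd^2\mid\fa}\iota(\fa\fd^{-2})\,T_{\fa\fd^{-2}}.
\end{equation}
The second is the usual normalized Hecke operator. Let $\fn=\fn_1\fn_2$. For $\bK_\fn$-invariant $U_1,U_2$ we have
\begin{equation}\label{split}
\langle T_\fn U_2,U_1\rangle\ple Q^{-1/2}\sum_{\fd_1\mid\fn_1}\sum_{\fd_2\mid\fn_2}\ \prod_{j=1,2}\nr(\fd_j)^{1/2}\|T_{\fd_j}U_j\|_2 .
\end{equation}
Indeed, M\"obius inversion in \eqref{hecke} writes $Q^{1/2}T_\fn$ as a combination of the $\bT(\fa)$, $\fa\mid\fn$, with bounded coefficients. Write $\fa=\fa_1\fa_2$ with $\fa_j\mid\fn_j$. By the Hecke relations, $\bT(\fa)$ is a sum of terms $\pm\bT(\fa_1\fd^{-1})\bT(\fa_2\fd^{-1})$ over the square-free common divisors $\fd$ of $\fa_1$ and $\fa_2$. Now apply \eqref{hecke} and the Cauchy--Schwarz inequality.

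\section{Products of two incomplete Eisenstein series}
In this section $Z>0$ is a parameter, $c>1$ is a constant, and all ideals and group elements have norm $\ll C^{O(1)}$. The symbol $\ple$ is also allowed to hide a factor $(1+Z^{-1})^{O(1)}$.

\subsection{The off-diagonal part}
For $\Psi\in C_c^\infty(\cY^2)$ and $h\in G^0$, put
$$O_h\Psi(g)=\sum_{\substack{\gamma,\gamma'\in B_F\bsl G_F\\ \gamma\ne\gamma'}}\Psi([\gamma gh],[\gamma'g]).$$
If $R(g_1,g_2)$ denotes the action of $G_\infty^0\times G_\infty^0$ on $C_c^\infty(\cY^2)$, then
\begin{equation}\label{equiv}
O_hR(g_1,g_2)=R(g_2)\,O_{g_2^{-1}hg_1}.
\end{equation}
For $f,f'\in C_c^\infty(\cY)$, we set
\begin{equation}\label{U}
U_h(f,f')=R(h)E(f)\cdot\overline{E(f')}=O_h(f\otimes\bar f')+E(R(h)f\cdot\bar f').
\end{equation}
The last term has no cuspidal part.

\begin{lem}\label{off}
Suppose $|\Psi|\le Z$, and that $\Psi$ is supported in $y,y'\in[Z/c,cZ]$. Then $\|O_h\Psi\|_2\ple1$. If $Z>c\|h\|$, then $O_h\Psi=0$.
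\end{lem}
\begin{proof}
By \eqref{height}, $y(\gamma gh)y(\gamma'g)\le\|h\|^2$, which gives the second claim. Let $m(g)$ be the number of pairs $\gamma\ne\gamma'$ for which both heights lie in $[Z/c,cZ]$. Then $m(g)\ple1$ by \eqref{height}, so $\|O_h\Psi\|_2^2\ple Z^2\int_Xm(g)\,dg$.

The group $G_F$ is transitive on pairs of distinct cosets, with stabilizer $H_F$. Hence $\int_Xm(g)\,dg$ is the measure of the set of $g=a(t)nk\in H_F\bsl G_\A$ for which $y(g)=|t|_\A$ and $y(w_0gh)=|t|_\A^{-1}y(w_0nkh)$ both lie in $[Z/c,cZ]$. The integral over $t$ is $O(1)$, and $y(w_0nkh)\gg Z^2$ on this set. Its measure is therefore
$$\ll Z^{-2-2\e}\int_\bK\int_{N_\A}y(w_0nkh)^{1+\e}dn\,dk\ll Z^{-2-2\e}\int_\bK y(kh)^{-\e}dk\ple Z^{-2},$$
by the formula for the spherical intertwining integral.
\end{proof}

We call $f$ {\it elementary} if $f(y,\alpha)=Z^{1/2}\omega(y/Z)\prod_ve^{2im_v\alpha_v}$, where $m_v\in\Z$ and $\omega$ is smooth, balanced, supported in $[1/c,c]$ and bounded by $1$.

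\begin{lem}\label{three}
Let $f,f'$ be elementary and $U=U_h(f,f')$. Then
$$\|U^\cus\|_2\ple1,\qquad\|U^\cont\|_2^2\ple1+Z\|h\|^{-1},\qquad\|U^\res\|_2\ple\|h\|^{-1}.$$
If $Z>c\|h\|$, then $U^\cus=0$.
\end{lem}
\begin{proof}
The claims on $U^\cus$ follow from \eqref{U} and Lemma~\ref{off}. The function $R(h)f\cdot\bar f'$ is bounded by $Z$, and it vanishes at $a(t)k$ unless $|t|_\A\asymp Z$ and $y(kh)\asymp1$. Such $k$ have measure $\ll\Xi(h)$. Thus $\|R(h)f\cdot\bar f'\|_2^2\ll Z\,\Xi(h)$, and the bound for $U^\cont$ follows from \eqref{planch} and Lemma~\ref{off}.

The function $U$ is invariant under $\bK_\fin\cap h\bK_\fin h^{-1}$, which contains a conjugate of $a(\prod_v\fo_v^\times)$. So only the finitely many $\chi$ unramified at all finite places occur in $U^\res$. For these, $\langle R(h)E(f),(\chi\circ\det)E(f')\rangle\ple\|h\|^{-1}$ by \eqref{decay} and \eqref{planch}, since $E(f)=E(f)^\cont$.
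\end{proof}

\subsection{An exchange of finite and real places}

\begin{lem}\label{recip}
Let $f,f'$ be elementary, $g\in G_\infty^0$ and $p\in G_\fin$. Then
$$\langle R(p)U_g(f,f')^\cus,U_g(f,f')^\cus\rangle-\langle R(g)U_p(f,f)^\cus,U_p(f',f')^\cus\rangle\ple\frac1{\|g\|}+\frac1{\|p\|}.$$
\end{lem}
\begin{proof}
If $Z>c\max(\|g\|,\|p\|)$, both terms vanish. Assume the contrary. Without the superscripts the two inner products are equal, since both are the integral of
$$R(pg)E(f)\cdot\overline{R(p)E(f')}\cdot\overline{R(g)E(f)}\cdot E(f').$$
The function $U_g(f,f')$ is $\bK_\fin$-invariant, while $U_p(f,f)$ and $U_p(f',f')$ are $\bK_\infty^0$-invariant. By Lemma~\ref{three} and \eqref{decay}, the residual and continuous parts contribute
$$\ple\|g\|^{-2}+\|p\|^{-2}+\|p\|^{-1}(1+Z\|g\|^{-1})+\|g\|^{-1}(1+Z\|p\|^{-1}),$$
and this is $\ll\|g\|^{-1}+\|p\|^{-1}$.
\end{proof}

The next proposition replaces the Ramanujan conjecture in our argument. For $M\ge1$ put
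$$\cN_\fa(M)=\nr(\fa)^{-1/2}+M^{-1/2}+M^{\theta-1/2}\,\nr(\fa)^{-\theta(1-2\theta)}.$$

\begin{prop}\label{ram}
Let $\Psi=Z\,\Omega(y/Z,\alpha,y'/Z,\alpha')$, where $\Omega$ is balanced and flat of order $2d+3$ on $\cY^2$. For $g\in G_\infty^0$ and any integral ideal $\fa$,
$$\|T_\fa(O_g\Psi)^\cus\|_2\ple\cN_\fa(\|g\|).$$
\end{prop}
\begin{proof}
Put $M_v=\|g_v\|$, $M=\|g\|$ and $M'=\min(M,\nr(\fa)^{1-2\theta})$. Write $M'=\prod_vM'_v$ with $1\le M_v'\le M_v$. For $k,k'\in\bK_\infty^0$ set
$$g(k,k')=mkzk'm,\qquad m=(a(M'_v))_v,\quad z=(a(M_v^2/M_v'^2))_v.$$
Thus $\|m\|^2=M'$ and $\|z\|=M/M'$. We first show that, for elementary $f,f'$,
\begin{equation}\label{mean}
\iint\|T_\fa U_{g(k,k')}(f,f')^\cus\|_2^2\,dk\,dk'\ple\cN_\fa(M)^2.
\end{equation}

Let $S=\int_{\bK^0_\infty}R(km)\,dk$, $U=U_p(f,f)^\cus$ and $U'=U_p(f',f')^\cus$. By Lemma~\ref{recip} with $f'=f$, followed by \eqref{decay}, Lemma~\ref{three} and \eqref{Xi},
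$$\|SU\|_2^2=\int\langle R(m^{-1}km)U,U\rangle\,dk\ple\|p\|^{2\theta-1}+M'^{-1}.$$
The same holds for $U'$. Since $m^{-1}=w_\infty mw_\infty^{-1}$, we obtain from \eqref{decay}
$$\iint\langle R(g(k,k'))U,U'\rangle\,dk\,dk'=\langle R(z)SU,SU'\rangle\ple\Bigl(\frac{M'}M\Bigr)^{1-2\theta}\bigl(\|p\|^{2\theta-1}+M'^{-1}\bigr).$$

For any $\bK_\fa$-invariant $U''$, the number $\|T_\fa U''\|_2^2$ is the mean of $\langle R(p)U'',U''\rangle$ over $p\in h_\fa^{-1}\bK_\fa h_\fa$. By \eqref{Xi}, the mean of $\|p\|^{-1}$ is $\ple\nr(\fa)^{-1}$, and by Jensen's inequality the mean of $\|p\|^{2\theta-1}$ is $\ple\nr(\fa)^{2\theta-1}\le M'^{-1}$. Similarly the mean of $\|g(k,k')\|^{-1}$ is $\ple M^{-1}$. By Lemma~\ref{recip}, the left-hand side of \eqref{mean} is therefore
$$\ple\nr(\fa)^{-1}+M^{-1}+M^{2\theta-1}M'^{-2\theta}\ll\cN_\fa(M)^2.$$

Now restrict the angles of $k$ and $k'$ to $[-\pi/8,\pi/8]$. Looking at the upper left entry, we see that $\|g(k,k')_v\|\asymp M_v$. By the Cartan decomposition, $g=b_2^{-1}g(k,k')b_1$ with $b_1,b_2$ in a fixed compact subset of $G_\infty^0$. By \eqref{equiv},
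$$\|T_\fa(O_g\Psi)^\cus\|_2=\|T_\fa(O_{g(k,k')}R(b_1,b_2)\Psi)^\cus\|_2,$$
and $R(b_1,b_2)\Psi$ is of the same kind as $\Psi$. Expand it in a Fourier series in the $2d+2$ variables $\log(y/Z),\alpha,\log(y'/Z),\alpha'$, multiplied by fixed cutoffs in $y/Z$ and $y'/Z$. In each of these two variables apply the projection $\omega\mapsto\omega-\omega_*\int\omega(y)y^{-2}dy$, where $\omega_*$ is a fixed bump function with $\int\omega_*(y)y^{-2}dy=1$. This leaves the sum unchanged and makes every term balanced.

We obtain $R(b_1,b_2)\Psi=\sum_{j\in\Z^{2d+2}}c_jf_j\otimes\bar f'_j$, where $c_j\ll(1+|j|)^{-2d-3}$ and the $f_j,f_j'$ are elementary and independent of $k,k'$. Hence
$$\|T_\fa(O_g\Psi)^\cus\|_2\ll\sum_j(1+|j|)^{-2d-3}\,\|T_\fa U_{g(k,k')}(f_j,f'_j)^\cus\|_2.$$
Integrate over the restricted $k,k'$, and use the Cauchy--Schwarz inequality and \eqref{mean}.
\end{proof}

\subsection{Atoms}
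Put $\mu_v=\kappa/l_v$ and $\mu=\prod_v\mu_v$. Let $Y>0$ and take $Z=(Y\mu)^{-1}$, so that $Z^{-1}\le Y/L$. An {\it atom} with centre $(\xi,\xi')\in[-1/2,1/2]^{2d}$ is a function on $\cY^2$ of the form
$$\Psi=(Y\mu)^{-1}\,\Omega\Bigl(Yy,\Bigl(\frac{\alpha_v-\xi_v}{\mu_v}\Bigr)_v,Yy',\Bigl(\frac{\alpha'_v-\xi'_v}{\mu_v}\Bigr)_v\Bigr),$$
where $\Omega$ is balanced and flat of order $2d+3$ on $(\R_{>0}\times\R^d)^2$. From now on, $(|\cdot|_*,\cN_*)$ stands for either of the pairs
\begin{equation}\label{semi}
\begin{aligned}
|\Psi|_*&=\|O_{h_\fa}\Psi\|_2,&\cN_*&=1;\\
|\Psi|_*&=\|T_\fa(O_1\Psi)^\cus\|_2,&\cN_*&=\cN_\fa.
\end{aligned}
\end{equation}
Each seminorm comes from a continuous Hermitian form $(\,,)_*$ on $C_c^\infty(\cY^2)$. By \eqref{equiv} it is invariant under $R(g,g)$ for $g\in G_\infty^0$.

\begin{cor}\label{atom}
An atom with centre $(\xi,\xi')$ satisfies $|\Psi|_*\ple\cN_*(M)$, where $M=\prod_v(1+|\xi_v-\xi'_v|/\mu_v)$.
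\end{cor}
\begin{proof}
Put $g_1=(a(\mu_v)k_{\xi_v})_v$ and $g_2=(a(\mu_v)k_{\xi'_v})_v$. We have
$$(y,\alpha)g_1=\Bigl(y\prod_v\frac{\mu_v}{\cos^2\alpha_v+\mu_v^2\sin^2\alpha_v},\ \bigl(\xi_v+\arctan(\mu_v\tan\alpha_v)\bigr)_v\Bigr).$$
So $\Psi_0=R(g_1,g_2)\Psi$ is supported where all $\tan\alpha_v$ and $\tan\alpha'_v$ are $O(1)$, and it satisfies the hypothesis of Proposition~\ref{ram}. By \eqref{equiv}, $O_h\Psi=R(g_2^{-1})O_{g_2hg_1^{-1}}\Psi_0$. Since $\|g_2g_1^{-1}\|\asymp M$, Lemma~\ref{off} and Proposition~\ref{ram} give the result.
\end{proof}

\section{The test function and its norm}

\subsection{Construction}
Let $\nu\in[0,1/3]$. For $v\in\Sigma_\infty$ put
$$\Delta_v=l_v^\nu,\qquad K_v=l_v/\Delta_v,\qquad V_v=(l_v/\Delta_v^3)^{1/2},\qquad\beta_v=\kappa(\Delta_v/l_v)^{1/2}.$$
The letters $\Delta,K,V,\beta$, and later $A,\delta$, denote the products over $v$ of the corresponding local parameters. Note that
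\begin{equation}\label{par}
V_v\ge1,\qquad V_v\beta_v=\kappa/\Delta_v,\qquad\beta_v/\mu_v=K_v/V_v\ge1.
\end{equation}
Fix a non-zero $\chi_0\in C_c^\infty((0,1))$ with $\chi_0\ge0$. For $x\in\cB=\prod_v[0,V_v]$, define functions supported near $\alpha=0$ by
$$\phi_x(\alpha)=\beta^{-1/2}\prod_v\chi_0\Bigl(\frac{\alpha_v}{\beta_v}-x_v\Bigr)e^{-il_v\alpha_v/2},\qquad f_x(y,\alpha)=Y^{-1/2}\omega(Yy)\,\phi_x(\alpha).$$
Here $Y>0$, and $\omega$ is balanced and flat of order $5d+3$ on $\R_{>0}$. Given two such pairs $(Y_j,\omega_j)$, with associated functions $f_x^j$, we set
$$\Theta=\int_\cB R(w_\infty)E(f^1_x)\cdot R(h_\fn)E(f_x^2)\,dx.$$
In this section $\ple$ may also hide factors $(1+Y/L)^{O(1)}$ and $(1+Y_j/L)^{O(1)}$.

\subsection{An orthogonality estimate}
Let $A_v\in\{1,2,4,\dots\}$ with $A_v\le2V_v$. Let $\cR_A$ be the set of $(x,x')\in\cB^2$ such that $A_v\le1+|x_v-x'_v|<2A_v$ for all $v$. These $O((\log C)^d)$ sets cover $\cB^2$. Put
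$$M_A=\prod_{v:\,A_v\ge4}A_vK_v/V_v.$$

\begin{prop}\label{orth}
For both pairs in \eqref{semi},
$$\iint_{\cR_A}|f_x\otimes\bar f_{x'}|_*^2\,dx\,dx'\ple VA\,\cN_*(M_A)^2.$$
\end{prop}
\begin{proof}
Write $\Psi_{x,x'}=f_x\otimes\bar f_{x'}$.

{\it Step 1: reduction to boxes.} Fix $\rho\in C_c^\infty((-1,1))$ with $\sum_{n\in\Z}\rho(t-n)=1$, and $\rho_0\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. For $\delta_v\in\{\mu_v,2\mu_v,4\mu_v,\dots\}$ and $n_v\in\Z$, put
$$\psi_{\delta,n}=\prod_v\rho\Bigl(\frac{\alpha_v'}{\delta_v}-n_v\Bigr)\Bigl\{\rho_0\Bigl(\frac{\alpha_v-\alpha'_v}{\delta_v}\Bigr)-\rho_0\Bigl(\frac{2(\alpha_v-\alpha'_v)}{\delta_v}\Bigr)\Bigr\},$$
where the second $\rho_0$ is omitted if $\delta_v=\mu_v$. These functions form a partition of unity. We shall prove that
\begin{equation}\label{box}
\iint_{\R^{2d}}|\psi_{\delta,n}\Psi_{x,x'}|_*^2\,dx\,dx'\ple(\delta/\beta)^2\,\cN_*(\delta/\mu)^2.
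\end{equation}
For $x,x'$ outside $\cB$, the product $\psi_{\delta,n}\Psi_{x,x'}$ is defined by the same formula on the small box which supports $\psi_{\delta,n}$.

On $\cR_A$ only scales $\delta_v\ll A_v\beta_v\ll\kappa$ occur, and $\delta_v\asymp A_v\beta_v$ if $A_v\ge4$. Thus $\delta/\mu\gg M_A$ by \eqref{par}. At a given scale, $n_v$ takes $O(V_v\beta_v/\delta_v)$ values in all, and $O(1+\beta_v/\delta_v)$ values for given $(x,x')$. By the Cauchy--Schwarz inequality and \eqref{box}, the integral in the proposition is
$$\ple\max_{(\delta_v)}\ \cN_*(M_A)^2\prod_v\Bigl(1+\frac{\beta_v}{\delta_v}\Bigr)\frac{V_v\beta_v}{\delta_v}\cdot\frac{\delta_v^2}{\beta_v^2}\ll VA\,\cN_*(M_A)^2.$$

{\it Step 2: a family of translates.} A rotation only shifts $x,x'$ and the box, so in \eqref{box} we may assume $n=0$. Write $\psi=\psi_{\delta,0}$, $\alpha_v=\delta_vt_v$ and $\alpha_v'=\delta_vt_v'$. Let each $u_v=(u_{v1},u_{v2})$ range over a small fixed disc about $0$, and put
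$$g_u=\Bigl(\mat{\exp u_{v1}}{u_{v2}/\delta_v}01\Bigr)_v\in G_\infty^0.$$
This element maps $t_v$ to $\tau_v(t_v)$ and multiplies $y$ by $\dot\tau(t)=\prod_v\frac{d\tau_v}{dt}(t_v)$, where
$$\tau_v(t)=\delta_v^{-1}\arctan\frac{e^{u_{v1}}\tan(\delta_vt)}{1+u_{v2}\delta_v^{-1}\tan(\delta_vt)}.$$
For $|t|\le5$ this is smooth in $(\delta_v,u_v,t)$ up to $\delta_v=0$, where it equals $e^{u_{v1}}t/(1+u_{v2}t)$. We may assume $|\tau_v(t)-t|\le1/10$. The translate $\Psi_{u,x,x'}=R(g_u,g_u)(\psi\Psi_{x,x'})$ equals
\begin{multline*}
(Y\beta)^{-1}\omega(Yy\,\dot\tau(t))\,\overline{\omega(Yy'\dot\tau(t'))}\ \psi\bigl((\delta_v\tau_v(t_v))_v,(\delta_v\tau_v(t'_v))_v\bigr)\\
\times\prod_v\chi_0\Bigl(\frac{\delta_v\tau_v(t_v)}{\beta_v}-x_v\Bigr)\chi_0\Bigl(\frac{\delta_v\tau_v(t'_v)}{\beta_v}-x'_v\Bigr)\cdot e^{-iS(u;t,t')},
\end{multline*}
with $S(u;t,t')=\frac12\sum_vl_v\delta_v\{\tau_v(t_v)-\tau_v(t'_v)\}$.

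At $\delta_v=0$ and $u_v=0$, the $u_v$-gradient of $\tau_v(t)-\tau_v(t')$ is $(t-t',\,t'^2-t^2)$. This map is injective with non-zero Jacobian off the diagonal. Hence it is bi-Lipschitz on
$$\mathcal D=\{(t,t')\in[-5,5]^2\mid|t-t'|\ge1/4\}.$$
The same is true for small $\delta_v$ and $u_v$, because the perturbation is $C^1$-small on $[-5,5]^2$.

{\it Step 3: decomposition into atoms.} For $\bj=(j_v,j'_v)_v\in\Z^{2d}$ put $\bt_\bj=(j_v\mu_v/\delta_v,\,j'_v\mu_v/\delta_v)_v$ and
$$\Psi^\bj_{u,x,x'}=e^{iS(u;\bt_\bj)}\,\Psi_{u,x,x'}\prod_v\rho(\alpha_v/\mu_v-j_v)\rho(\alpha'_v/\mu_v-j'_v).$$
Only indices with $\bt_\bj\in[-5,5]^{2d}$ occur, and there are $O((\delta/\mu)^2)$ of them. If $\delta_v>100\mu_v$, the $v$-component of $\bt_\bj$ lies in $\mathcal D$. Let $\varrho(u)$ be a fixed smooth probability density supported in the discs. By the invariance of $|\cdot|_*$, the left-hand side of \eqref{box} equals
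\begin{equation}\label{TT}
\sum_{\bj,\bm}\int\varrho(u)\,e^{iS(u;\bt_\bm)-iS(u;\bt_\bj)}\mathcal A_{\bj\bm}(u)\,du,
\end{equation}
where $\mathcal A_{\bj\bm}(u)=\iint(\Psi^\bj_{u,x,x'},\Psi^\bm_{u,x,x'})_*\,dx\,dx'$.

The function $\mathcal A_{\bj\bm}$ vanishes unless the $v$-components of $\bt_\bj$ and $\bt_\bm$ differ by $O(\beta_v/\delta_v)$ for all $v$. In its defining integral, shift $x_v$ by $\delta_v\tau_v(j_v\mu_v/\delta_v)/\beta_v$, and shift $x'_v$ likewise. Then $x$ and $x'$ are confined to a bounded set, and the argument of $\chi_0$ becomes
$$(\delta_v/\beta_v)\{\tau_v(t_v)-\tau_v(j_v\mu_v/\delta_v)\}-x_v.$$
On the supports of both pieces, its derivatives in $u$ and $\alpha_v/\mu_v$ are $O(1)$, since $\mu_v\le\min(\beta_v,\delta_v)$. The same holds for the remaining phase $S(u;t,t')-S(u;\bt_\bj)$ of $\Psi^\bj$, and for that of $\Psi^\bm$, since $l_v\mu_v\le1$.

Consequently every $u$-derivative of order $\le3d$ of either piece is $\mu/\beta$ times an atom. For these atoms $M\asymp\delta/\mu$. By Corollary~\ref{atom}, the derivatives of $\mathcal A_{\bj\bm}$ of order $\le3d$ are $\ple(\mu/\beta)^2\cN_*(\delta/\mu)^2$.

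The phase in \eqref{TT} is a sum of functions of the separate variables $u_v$. Suppose $\delta_v>100\mu_v$. By Step 2, the gradient of the $v$-th function is $\gg l_v\mu_v|\bj_v-\bm_v|=\kappa|\bj_v-\bm_v|$, and its higher derivatives are $O(\kappa|\bj_v-\bm_v|)$. We integrate by parts three times at each such place where this quantity exceeds $1$. At places with $\delta_v\le100\mu_v$ we have $|\bj_v-\bm_v|\ll1$. Thus \eqref{TT} is
$$\ple(\mu/\beta)^2\cN_*(\delta/\mu)^2\sum_{\bj,\bm}\prod_v(1+\kappa|\bj_v-\bm_v|)^{-3}\ple(\delta/\beta)^2\cN_*(\delta/\mu)^2.$$
This proves \eqref{box}.
\end{proof}

\subsection{An estimate of the norm}

\begin{prop}\label{norm}
Let $\fq$ be an integral ideal prime to $\fn$, with $\nr(\fq)\ll C^{O(1)}$. Then
$$\langle T_\fq\Theta,\Theta\rangle\ple\frac V{\nr(\fq)}+\frac{V^2}{Q^{1/2}}\prod_{j=1,2}\Bigl(1+\frac\Delta{Y_j\nr(\fq)^{1/2}}\Bigr)^{1/2}+V^2Q^{\theta-1/2}.$$
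If $\fq=\fo$ and $\fn=\fn_1\fn_2$, the last term may be replaced by $V^2\cN_{\fn_1}(K)\,\cN_{\fn_2}(K)$.
\end{prop}
\begin{proof}
Put $U^j=U_{h_\fq}(f_x^j,f^j_{x'})$. These functions are $\bK_\fn$-invariant, and regrouping the four factors gives
\begin{equation}\label{regroup}
\langle T_\fq\Theta,\Theta\rangle=\langle R(h_\fq)\Theta,\Theta\rangle=\iint_{\cB^2}\langle R(h_\fn)U^2,R(w_\infty)\overline{U^1}\rangle\,dx\,dx'.
\end{equation}
We treat the three parts of the spectrum in turn.

As in Lemma~\ref{three}, $\|U^{j,\res}\|_2^2\ll\sum_\chi|\langle(\chi\circ\det)\,T_\fq E(f_x^j),E(f^j_{x'})\rangle|^2$, with boundedly many $\chi$. By Young's inequality and \eqref{planch}, the map $b\mapsto\int b(x')E(f^j_{x'})\,dx'$ from $L^2(\cB)$ to $L^2(X)$ has norm $O(1)$. So does its adjoint. Since $\|T_\fq E(f^j_x)\|_2^2\ple\nr(\fq)^{-1}$ by \eqref{decay}, we get $\iint\|U^{j,\res}\|_2^2\ple V/\nr(\fq)$. This gives the first term.

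The product $R(h_\fq)f^j_x\cdot\bar f^j_{x'}$ vanishes unless all $|x_v-x_v'|\le1$. In that case its squared norm is $\ll(Y_j\beta)^{-1}\Xi(h_\fq)$, as in Lemma~\ref{three}. By \eqref{par}, $\beta^{-1}\ple V\Delta$. Hence \eqref{U}, \eqref{planch} and Proposition~\ref{orth} give
$$\iint\|U^{j,\cont}\|_2^2\ple V^2\Bigl(1+\frac\Delta{Y_j\nr(\fq)^{1/2}}\Bigr),\qquad\iint\|U^{j,\cus}\|_2^2\ple V^2.$$
The second and third terms now follow from \eqref{decay} and the Cauchy--Schwarz inequality.

Finally let $\fq=\fo$. On each $\cR_A$, apply \eqref{split} to the cuspidal part of \eqref{regroup}, then the Cauchy--Schwarz inequality and Proposition~\ref{orth}. As $\nr(\fd)^{1/2}\cN_\fd(M)$ increases with $\nr(\fd)$, this part is
$$\ple\max_{(A_v)}\ VA\,\cN_{\fn_1}(M_A)\,\cN_{\fn_2}(M_A).$$
The product $\cN_{\fn_1}(M)\cN_{\fn_2}(M)$ is a sum of nine terms $bM^{-e}$ with $0<b\le1$ and $0\le e\le1$. For such $e$,
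$$AM_A^{-e}\ll\prod_v\max(1,V_vK_v^{-e})=\max(1,VK^{-e}),$$
because $V_vK_v^{-e}$ is a power of $l_v$ whose exponent is independent of $v$. So the cuspidal part is $\ple V+V^2\cN_{\fn_1}(K)\cN_{\fn_2}(K)$.
\end{proof}

\section{Explicit formula of the period integral}
From now on $\pi\in\Pi_\cus(l,\fn)$ has conductor exactly $\fn$. Put
$$\Gamma_l(s)=\prod_v\Gamma_\C(s+l_v/2),\qquad\Lambda(s)=(QD_F^2)^{s/2}\,\Gamma_l(s)\,L_\fin(1/2+s,\pi).$$
The function $\Lambda$ is entire and bounded in vertical strips, and $\Lambda(-s)=\pm\Lambda(s)$.

\subsection{The cusp form}
Let $\varphi^{\rm new}(g)=\sum_{\xi\in F^\times}W(a(\xi)g)$, where $W=\prod_vW_v$ is a Whittaker function for the standard additive character, chosen as follows. At a real place,
$$W_v(a(t)k_\alpha)=2|t|^{l_v/2}e^{2\pi t}e^{il_v\alpha}\quad(t<0),\qquad W_v(a(t)k_\alpha)=0\quad(t>0).$$
At a finite place with different exponent $d_v$, $W_v(g)=W_v^\circ(a(\varpi_v^{d_v})g)$, where $W_v^\circ$ is the new vector for an unramified additive character and $W_v^\circ(1)=1$.

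The Rankin--Selberg formula \cite[Lemma 6.4]{ST} expresses $\|\varphi^{\rm new}\|_2^2$ through the adjoint $L$-value at $1$, whose finite part is $\ple1$. It gives $\|\varphi^{\rm new}\|_2^2\ple\prod_v2^{-l_v}\Gamma_\C(l_v)\asymp\Gamma_l(0)^2L^{1/2}$. We use the vector
$$\varphi=\int_{\prod_v[-\beta_v,\beta_v]}R((a_{r_v})_v)\,\varphi^{\rm new}\,dr.$$
The normalized matrix coefficient of $W_v$ at $a_r$ is $(\cosh r)^{-l_v}$, whose integral over $\R$ is $O(l_v^{-1/2})$. Hence
\begin{equation}\label{phinorm}
\|\varphi\|_2^2\ple\Gamma_l(0)^2\beta.
\end{equation}

For $s=(s_1,s_2)$ with $\Re s_j>1/2$, we define a holomorphic function by the absolutely convergent integral
$$I(s)=\int_X\varphi\int_\cB R(w_\infty)E(y^{1/2+s_1}\phi_x)\cdot R(h_\fn)E(y^{1/2+s_2}\phi_x)\,dx\,dg.$$

\begin{prop}\label{period}
There are an entire function $J(s)$ and a number $J_0>0$ such that
$$I(s)=\frac{Q^{1/2}}{\iota(\fn)}\cdot\frac{\Lambda(s_1+s_2)\Lambda(s_2-s_1)\,J(s)}{D_F^{s_1+s_2}\,\Gamma_l(s_1+s_2)\,\zeta(1+2s_1)\,\zeta(1+2s_2)},$$
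and such that $J_0\gg\kappa^dV\beta L^{-1/2}$ and $J(s)/J_0-1\ll\kappa\,e^{|s_1|+|s_2|}$ on $\C^2$.
\end{prop}

By analytic continuation we may assume that $\Re(s_2-s_1)$ is large. Expand both Eisenstein series. The pairs of equal cosets contribute zero, since $\varphi$ is cuspidal. The other pairs unfold to an integral over $H_F\bsl G_\A$, and the Fourier expansion of $\varphi$ turns this into an integral over $G_\A$. Thus $I(s)=\prod_vI_v(s)$, with local integrals which we now evaluate.

\subsection{An evaluation of non-archimedean integrals}
Let $v$ be finite, $q=q_v$, $e={\rm ord}_v\fn$ and $h=a(\varpi_v^{-e})$. Then
\begin{align*}
I_v(s)&=\int_{G_v}W_v(g)\,y(w_0g)^{1/2+s_1}y(gh)^{1/2+s_2}dg\\
&=q^{d_v(s_2-s_1)}\int_{\bK_v}\int_{F_v^\times}W_v^\circ(a(t)k)\,W_{s_1}(a(t))\,|t|_v^{s_2-1/2}\,y(kh)^{1/2+s_2}\,d^\times t\,dk.
\end{align*}
Here $W_{s_1}$ is the Jacquet integral of $y^{1/2+s_1}$ for the unramified character. For $m\ge0$ we have (see \cite[\S4.6]{Bump})
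$$W_{s_1}(a(\varpi_v^m))=\zeta_v(1+2s_1)^{-1}q^{-m/2}\sum_{j=0}^mq^{(m-2j)s_1}.$$
Also $W_v^\circ(a(\varpi_v^m))=q^{-m/2}\lambda(\fp_v^m)$, where $\lambda$ denotes the Dirichlet coefficients of $L_\fin(s,\pi)$. Both functions vanish for $m<0$. The sum
$$\sum_{m\ge0}\lambda(\fp_v^m)\,q^{-m(1/2+s_2)}\sum_{j=0}^mq^{(m-2j)s_1}$$
equals $\prod_\pm L(1/2+s_2\pm s_1,\pi_v)$ if $e\ge1$, and this product divided by $\zeta_v(1+2s_2)$ if $e=0$.

Let $e\ge1$. If $k$ has bottom row $(k_1,k_2)$, then $y(kh)=q^e\max(q^e|k_1|_v,|k_2|_v)^{-2}$. So $y(kh)^{1/2+s_2}$ is $q^{e(1/2+s_2)}\zeta_v(1+2s_2)^{-1}$ times the characteristic function of $\bK_0(\fp_v^e)$, plus a right $\bK_0(\fp_v^{e-1})$-invariant function. The latter contributes zero because $W^\circ_v$ is new. In all cases, therefore,
\begin{equation}\label{finite}
I_v(s)=\frac{q^{d_v(s_2-s_1)+e(1/2+s_2)}}{\iota(\fp_v^e)}\cdot\frac{\prod_\pm L(1/2+s_2\pm s_1,\pi_v)}{\zeta_v(1+2s_1)\,\zeta_v(1+2s_2)}.
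\end{equation}

\subsection{An evaluation of archimedean integrals}
Let $v$ be real and $z=s_2-s_1$. For $g=(g_{ij})$ with $\det g>0$, put $z_1=g_{11}+ig_{12}$ and $z_2=g_{22}-ig_{21}$. Then
\begin{equation}\label{shin}
\int_{\R^\times}W_v(a(t)g)|t|^zd^\times t=\Gamma_\C(z+l_v/2)\,\Phi_z(g),
\end{equation}
where
$$\Phi_z(g)=\Bigl(\frac{\det g}{z_1z_2}\Bigr)^{l_v/2}\Bigl(\frac{z_1}{z_2}\Bigr)^{-z}.$$
Indeed, both sides transform in the same way under the diagonal torus and the rotations, and at $g=n(x)$ both equal $\Gamma_\C(z+l_v/2)(1+ix)^{-z-l_v/2}$. The function $\Phi_z$ is the Shintani function of \cite[Lemma 3.2]{ST}.

We parametrize the relevant part of $H_v\bsl G_v$ by $g=\mat{\cos\alpha}{-\sin\alpha}{\sin\alpha'}{\cos\alpha'}$. Put $\alpha_\pm=\alpha\pm\alpha'$. The angles of $w_0gw_0$ and $g$ are $\alpha$ and $\alpha'$, and both have height $\cos\alpha_-$. The quotient measure is $d\alpha\,d\alpha'/(\pi\cos^2\alpha_-)$. By \eqref{shin}, $I_v(s)=\Gamma_\C(z+l_v/2)J_v(s)$ with
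$$J_v(s)=\int_{-\beta_v}^{\beta_v}\iint\Phi_z(ga_r)\,e^{-il_v\alpha_+/2}(\cos\alpha_-)^{s_1+s_2-1}\,b_v(\alpha,\alpha')\,d\alpha\,d\alpha'dr,$$
where
$$b_v(\alpha,\alpha')=\frac1{\pi\beta_v}\int_0^{V_v}\chi_0(\alpha/\beta_v-x)\,\chi_0(\alpha'/\beta_v-x)\,dx\ \ge0.$$
Together with \eqref{finite}, this proves the formula for $I(s)$ with $J=\prod_vJ_v$.

On the support of $b_v$ we have $|\alpha_-|\le\beta_v$ and $\alpha_+\ll\kappa/\Delta_v$. For the matrix $ga_r$,
$$z_1=e^{-i\alpha}\cosh r+ie^{i\alpha}\sinh r,\qquad z_2=e^{-i\alpha'}\cosh r-ie^{i\alpha'}\sinh r.$$
Hence $z_1/z_2=1+O(\kappa)$, and
$$e^{i\alpha_+}z_1z_2=1+(1+e^{2i\alpha_+})\sinh^2r-e^{i\alpha_+}\sin\alpha_-\sinh2r.$$
Taylor's formula gives
$$\log\frac{\cos\alpha_-}{e^{i\alpha_+}z_1z_2}=-\frac{(\alpha_--2r)^2}2+O\bigl(\beta_v^2/\Delta_v+\beta_v^4\bigr),$$
and the error is $O(\kappa/l_v)$. So the integrand of $J_v(s)$ equals
$$e^{-l_v(\alpha_--2r)^2/4}\,b_v(\alpha,\alpha')\cdot\exp O\bigl(\kappa(1+|s_1|+|s_2|)\bigr).$$
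Let $J_0$ be the product over $v$ of the same integrals with the last factor omitted. Their integrands are non-negative, so the estimate for $J/J_0-1$ follows. The integral over $r$ is $\gg\kappa l_v^{-1/2}$, and $\iint b_v\asymp V_v\beta_v$. This gives the lower bound for $J_0$ and completes the proof of Proposition~\ref{period}.\qed

\subsection{An approximate functional equation}
For $C^{-1}\le Y_0\le L$ and a constant $B_0\ge1$, put
$$\mathcal W=\prod_{j=1,2}(1+Y_j/L)^{B_0}(1+Y_0/Y_j)^{1/4}.$$

\begin{prop}\label{afe}
Suppose that $\int_X\varphi\,\Theta\,dg\ple\mathcal E\,\mathcal W\,\|\varphi\|_2$ for all pairs $(Y_j,\omega_j)$ as in \S4.1. Then
$$|L_\fin(1/2,\pi)|^4\ple1+QLY_0+QL\Delta V^{-1}\mathcal E^2.$$
\end{prop}
\begin{proof}
The function $\mathcal Z(s)=\Lambda(s_1+s_2)\Lambda(s_2-s_1)/\Gamma_l(0)^2$ is even in each variable. By the residue theorem,
$$L_\fin(1/2,\pi)^2=\frac4{(2\pi i)^2}\iint_{\Re s_j=1}\mathcal Z(s)\prod_j(1-4s_j^2)e^{s_j^2}\frac{ds_j}{s_j}.$$
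Since $\pi$ is tempered \cite{Bl}, the Phragm\'en--Lindel\"of principle gives $\Lambda(z)\ll\Gamma_l(0)C^{\sigma/2}$ for $|\Re z|\le\sigma$, for any fixed $\sigma>1/2$.

Put $m(z)=(Y_0/L)^z(1-z\log(Y_0/L))$, so that $1-m$ has a double zero at $0$. Insert
$$1=m(s_1)+(1-m(s_1))\,m(s_2)+(1-m(s_1))(1-m(s_2)).$$
In the first two terms move $(\Re s_1,\Re s_2)$ to $(1/2,\e)$ and $(\e,1/2)$, respectively. They contribute $\ple(CY_0/L)^{1/2}=(QLY_0)^{1/2}$.

In the third term insert, with $n=\lceil3/\e\rceil$,
$$1=(J/J_0)\,\mathcal M+(1-J/J_0)^n,\qquad\mathcal M=\sum_{0\le j<n}(1-J/J_0)^j.$$
By Proposition~\ref{period}, $\mathcal M$ is entire of exponential growth, and $(1-J/J_0)^n$ contributes $O(1)$. What remains is a constant multiple of
\begin{equation}\label{rest}
\frac{\iota(\fn)}{Q^{1/2}\,\Gamma_l(0)J_0}\iint_{\Re s_j=1}\mathcal K(s)\,(s_1-\tfrac12)(s_2-\tfrac12)\,I(s)\,ds_1\,ds_2,
\end{equation}
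where
$$\mathcal K(s)=D_F^{s_1+s_2}\frac{\Gamma_l(s_1+s_2)}{\Gamma_l(0)}\,\mathcal M(s)\prod_j(1+2s_j)e^{s_j^2}\,\frac{1-m(s_j)}{s_j}\,\zeta(1+2s_j).$$
This kernel is holomorphic for $\Re s_j>-1/2$. For $-1/3\le\Re s_j\le B_0+1$ it satisfies
$$\mathcal K(s)\ple\prod_j\max(L^{\Re s_j},Y_0^{\Re s_j})\,e^{-|s_j|^2/2}.$$

Fix $\omega^\circ\in C_c^\infty(\R_{>0})$ with $\sum_{Y\in2^\Z}\omega^\circ(Yy)=1$, and put
$$\omega^{(z)}(y)=\Bigl(y\frac d{dy}-1\Bigr)\bigl(\omega^\circ(y)\,y^{1/2+z}\bigr).$$
This function is balanced, and $(1+|z|)^{-5d-4}\omega^{(z)}$ is flat of order $5d+3$ when $\Re z$ is bounded. We have $(z-\frac12)y^{1/2+z}=\sum_YY^{-1/2-z}\omega^{(z)}(Yy)$. Hence the integral in \eqref{rest} is the absolutely convergent sum
$$\sum_{Y_1,Y_2\in2^\Z}\iint\mathcal K(s)\,Y_1^{-s_1}Y_2^{-s_2}\Bigl(\int_X\varphi\,\Theta\,dg\Bigr)ds_1\,ds_2,$$
where $\Theta$ is formed from the pairs $(Y_j,\omega^{(s_j)})$. The inner integral is entire in $s$.

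Move $\Re s_j$ to $-1/3$ if $Y_j<Y_0$, to $0$ if $Y_0\le Y_j\le L$, and to $B_0+1$ if $Y_j>L$. After multiplication by $\mathcal W$, the dependence on $Y_j$ is $(Y_j/Y_0)^{1/12}$, $1$ and $L/Y_j$ in the three cases. So the sum is $\ple\mathcal E\|\varphi\|_2$. By \eqref{phinorm}, the bound for $J_0$ and \eqref{par}, the expression \eqref{rest} is
$$\ple\frac{(QL)^{1/2}}{V\beta^{1/2}}\,\mathcal E\ple(QL\Delta/V)^{1/2}\,\mathcal E.\qedhere$$
\end{proof}

\section{Subconvexity estimates}
The hypotheses of Theorems~\ref{T1} and \ref{T2} pass to divisors of $\fn$, and the bounds increase with $\nr(\fn)$. So we may continue to assume that $\fn$ is the conductor of $\pi$. We take $B_0$ large enough to absorb the powers of $1+Y_j/L$ hidden in Proposition~\ref{norm}.

\subsection{The proof of Theorem~\ref{T1}}
Since $Q\le L$, we can choose $\nu\in[0,1/3]$ with $\Delta=(L/Q)^{1/3}$. Then
$$V=Q^{1/2},\qquad K=C^{1/3}\ge Q,\qquad QL\Delta=C^{2/3}.$$
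Take $Y_0=\Delta$. The Cauchy--Schwarz inequality and Proposition~\ref{norm} with $\fq=\fo$ allow $\mathcal E^2=V+V^2\cN_{\fn_1}(K)\cN_{\fn_2}(K)$ in Proposition~\ref{afe}. Thus, for any factorization $\fn=\fn_1\fn_2$,
\begin{equation}\label{final}
|L_\fin(1/2,\pi)|^4\ple C^{2/3}\bigl\{1+Q^{1/2}\cN_{\fn_1}(K)\,\cN_{\fn_2}(K)\bigr\}.
\end{equation}
For $\fn_2=\fo$ the expression in braces is $\ll K^{2\theta^2}=C^{2\theta^2/3}$, because $Q\le K$. This proves the last assertion of the theorem.

Put $\sigma_1=(1-2\theta)/(1-2\theta+4\theta^2)\in[2/3,1]$. From the definition of $\cN_\fa$,
$$\cN_\fa(K)\ll\nr(\fa)^{-1/2}\qquad\text{if }\nr(\fa)\le K^{\sigma_1}.$$
We have $\sigma_0=2\sigma_1/(3-\sigma_1)$. So for $\fp\mid\fn$, the hypothesis $\nr(\fp)\le L^{\sigma_0}$ gives $\nr(\fp)\le(\nr(\fp)L^2)^{\sigma_1/3}\le K^{\sigma_1}$.

Let $\fn_1$ be a divisor of $\fn$ of maximal norm subject to $\nr(\fn_1)\le K^{\sigma_1}$. Suppose that $\nr(\fn_2)>K^{\sigma_1}$. Then $\nr(\fn_1)<K^{1-\sigma_1}$. A prime $\fp\mid\fn_2$ has $\nr(\fp)\le\nr(\fn_1)$ by maximality, so $\nr(\fn_1\fp)<K^{2-2\sigma_1}\le K^{\sigma_1}$. This contradicts the choice of $\fn_1$. Hence both factors have norm at most $K^{\sigma_1}$, and \eqref{final} gives $|L_\fin(1/2,\pi)|^4\ple C^{2/3}$.\qed

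\subsection{The proof of Theorem~\ref{T2}}
We use the amplifier of Duke, Friedlander and Iwaniec \cite{DFI}. Let $C^\e\le P\le C$. There are $\gg P/\log P$ primes $\fp\nmid\fn$ with $P\le\nr(\fp)\le2P$. Since $\lambda(\fp)^2-\lambda(\fp^2)=1$, for each of them we can pick $\fq_\fp\in\{\fp,\fp^2\}$ with $|\lambda(\fq_\fp)|\ge1/2$. The operator
$$\mathbf A=\sum_\fp{\rm sgn}(\lambda(\fq_\fp))\,\bT(\fq_\fp)$$
acts on $\varphi$ by a scalar $\gg P/\log P$. Therefore $\int_X\varphi\,\Theta\,dg\ple P^{-1}\|\varphi\|_2\|\mathbf A\Theta\|_2$.

Take $Y_0=\Delta/P$. By \eqref{hecke} and Proposition~\ref{norm},
$$\langle\bT(\fq)\Theta,\Theta\rangle\ple\mathcal W^2\bigl\{V\nr(\fq)^{-1/2}+V^2Q^{-1/2}P+V^2Q^{\theta-1/2}\nr(\fq)^{1/2}\bigr\}.$$
The operator $\mathbf A^2$ is a sum of $O(P)$ copies of the identity and $O(P^2)$ terms $\pm\bT(\fq)$ with $P^2\le\nr(\fq)\le16P^4$. Thus $\|\mathbf A\Theta\|_2^2\ple\mathcal W^2(VP+V^2Q^{\theta-1/2}P^4)$, and Proposition~\ref{afe} gives
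$$|L_\fin(1/2,\pi)|^4\ple1+QL\Delta\,\bigl(P^{-1}+VQ^{\theta-1/2}P^2\bigr).$$

If $Q^{1-2\theta}\le L$, take $\Delta=(LQ^{2\theta-1})^{1/3}$ and $P=C^\e$. Then $V=Q^{1/2-\theta}$, and the bound is $\ple Q^{(2+2\theta)/3}L^{4/3}$. Otherwise take $\Delta=1$ and $P=C^\e(Q^{1-2\theta}/L)^{1/6}$. Then $V=L^{1/2}$, and the bound is $\ple Q^{(5+2\theta)/6}L^{7/6}$.\qed

\subsection{The proof of Theorem~\ref{T3}}
We have $\pi\otimes\eta\in\Pi_\cus(l,\fn\ff^2)$. With $\theta=7/64$, the right-hand side in Theorem~\ref{T2} is $\ll\nr(\fn)^{167/768+\e}L^{1/3+\e}$. Applying this to $\pi$ and to $\pi\otimes\eta$ gives the first assertion. Under the hypotheses of the second, every prime dividing $\ff$ has norm at most $L^{1/2}\le L^{\sigma_0}$, so Theorem~\ref{T1} applies to both factors.\qed

\end{document}
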